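\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ham}{\operatorname{Ham}_c}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Universality of the symplectic Banach-Mazur distance]{On the universality of the symplectic Banach-Mazur distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
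For every $n\ge 2$, we show that every separable metric space embeds, with bi-Lipschitz distortion arbitrarily close to $1$, into the star-shaped domains of $\RR^{2n}$ with the coarse symplectic Banach-Mazur distance. Bounded separable metric spaces embed isometrically. This strengthens a theorem of Cristofaro-Gardiner and Hind, who found quasi-flats of every finite rank when $n=2$. The obstruction is an intersection theorem for moment fibers near an irrational ray, which we prove with generating functions. Similar conclusions follow for open subsets of complete exact symplectic manifolds of dimension at least four, and for contact forms on the standard spheres.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Domains in $\RR^{2n}$}

Identify $\RR^{2n}$ with $\CC^n$. By a \emph{star-shaped domain} we mean a set
\[ \{0\}\cup\{z\neq 0 : \pi|z|^2<e^{u(z/|z|)}\}, \qquad u\in C(S^{2n-1}). \]
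We call it \emph{smooth} if $u$ is smooth, and we write $\cS_{2n}$ for the set of all star-shaped domains. Put $T\cdot U=\sqrt{T}\,U$ and $B(a)=\{\pi|z|^2<a\}$. The coarse \emph{symplectic Banach-Mazur distance} of Ostrover and Polterovich is the pseudo-metric
\[ d_{SM}(U,V)=\inf\{\ln T : U\hookrightarrow T\cdot V,\ V\hookrightarrow T\cdot U\}, \]
where the arrows are symplectic embeddings. Allowing only inclusions gives a metric $d_I\ge d_{SM}$, which is the uniform distance between the functions $u$.

Cristofaro-Gardiner and Hind \cite[Thm.~1.2]{CGH} proved that $(\RR^N,\|\cdot\|_\infty)$ embeds quasi-isometrically into $(\cS_4,d_{SM})$ for each $N$, with constants depending on $N$. Their obstructions are ECH capacities, which are specific to dimension four. More recently, Hind and Zhang \cite{HZ} showed that $\cS_4$ is not locally compact.

In higher dimensions, quasi-flats of every rank are known for two distances that place extra conditions on the embeddings. Usher \cite{U} treats the fine distance, which requires unknottedness. Zhang and Zhu \cite{ZZ} treat a distance on toric domains in which the coordinate hyperplanes are deleted and the embeddings must be exact and act trivially on $H^1$. For $d_{SM}$ itself and $n\ge3$, even the existence of quasi-flats of every finite rank has, to our knowledge, been open.

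We consider a more general question.

\begin{question}\label{que}
Which metric spaces occur, up to small distortion, inside $(\cS_{2n},d_{SM})$?
\end{question}

Since $d_{SM}\le d_I$ and $C(S^{2n-1})$ is separable, any such space is separable. There is no other restriction.

\begin{theorem}\label{thm:main}
Let $n\ge 2$ and $0<\eps<1$. Let $(Z,d)$ be a separable metric space and $Z_0\subset Z$ a bounded subset. There are toric domains $X_p\in\cS_{2n}$, $p\in Z$, such that
\[ (1-\eps)\,d(p,q)\le d_{SM}(X_p,X_q)\le d_I(X_p,X_q)\le(1+\eps)\,d(p,q) \]
for all $p,q\in Z$, and
\[ d_{SM}(X_p,X_q)=d_I(X_p,X_q)=d(p,q) \]
for all $p,q\in Z_0$.
\end{theorem}

\begin{example}
For every $n\ge2$, the space $\cS_{2n}$ contains quasi-flats of every rank, with constants independent of the rank. It also contains almost isometric copies of $c_0$, of $\ell^2$, of every finitely generated group with a word metric, and of $\cS_{2m}$ for every $m$. Every finite metric space occurs isometrically. The hypothesis $n\ge 2$ is needed, since on $\cS_2$ the distance depends only on area.
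\end{example}

Theorem~\ref{thm:main} settles the large-scale version of Question~\ref{que} completely.

\begin{corollary}
Let $n\ge2$. A metric space embeds quasi-isometrically into $(\cS_{2n},d_{SM})$ if and only if it lies within bounded distance of one of its countable subsets.
\end{corollary}

Indeed, such a space is quasi-isometric to the countable subset, to which the theorem applies. Conversely, the image of a quasi-isometric embedding has a countable dense subset, and we choose one preimage of each of its points.

\begin{remark}\label{rem:smooth}
By uniform approximation, the domains $X_p$ can be taken smooth at the cost of an arbitrarily small additive error.
\end{remark}

\begin{remark}
We do not know whether one can take $\eps=0$ for every unbounded $Z$. Also, the domains of \cite{CGH} are dynamically convex, and we make no such claim for ours.
\end{remark}

\subsection{Fibers near an irrational ray}

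Our lower bounds come from an intersection theorem. Write $z=(z_1,z')\in\CC\times\CC^{n-1}$ and
\[ \mu(z)=(\pi|z_1|^2,\pi|z'|^2)\in\RR^2_{\ge0}. \]
For $w\in\RR^2_{>0}$, the fiber $F_w=\mu^{-1}(w)$ is a coisotropic $S^1\times S^{2n-3}$. Put $\nu(\alpha)=(\alpha,1-\alpha)$. For an open interval $J\subset(0,1)$ and $b>0$, define the sector
\[ N(J,b)=\{r\nu(\alpha):\alpha\in J,\ 0<r<b\}. \]
Let $\Ham$ be the group of compactly supported Hamiltonian diffeomorphisms of $\CC^n$.

\begin{theorem}\label{thm:int}
Let $n\ge2$ and let $\alpha_0\in(0,1)$ be irrational. There is $\theta\in(0,1)$ such that, for every $b>1$, some open interval $J\subset(0,1)$ containing $\alpha_0$ has the following property. Suppose that $a>0$ and that $w=r\nu(\alpha)$ with $\alpha\in J$ and $a\le r<ab$. If $\phi\in\Ham$ satisfies
\[ \phi(F_w)\subset B(\theta a)\cup\mu^{-1}(N(J,ab)), \]
then $\phi(F_w)\cap F_w\ne\emptyset$.
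\end{theorem}

The model for this statement is the rigidity of product domains in $T^*T^n$, due to Sikorav \cite{S89} and Eliashberg \cite{El}. That rigidity uses the first cohomology of the domain, which a star-shaped domain lacks. The closest result for star-shaped domains is the four-dimensional theorem of Hind and Kerman \cite[Cor.~1.8]{HK}, extended in \cite{HZ}. It says that if $a/2\le r<a\le s$, then a Hamiltonian image of $F_{(r,s)}$ in the cylinder $\{\pi|z_1|^2<a\}$ meets some $F_{(r,t)}$ with $t\ge s$. Hind and Kerman use it to recover part of the profile of a toric domain, and we use Theorem~\ref{thm:int} in the same way. For our purposes it is essential that Theorem~\ref{thm:int} holds in all dimensions, that $b$ is arbitrary, and that $\theta$ does not depend on $b$.

\subsection{Exact symplectic manifolds}

Let $(M,\lambda)$ be a nonempty exact symplectic manifold that is \emph{complete}, meaning that its Liouville flow $\mathcal L^t$ exists for all $t\ge0$. For $T\ge1$ put $T\cdot U=\mathcal L^{\ln T}(U)$. Following \cite{CGH}, define $d^{(M,\lambda)}_{SM}$ on open subsets by the formula for $d_{SM}$, with the embeddings required to be restrictions of Hamiltonian diffeomorphisms of $M$.

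\begin{theorem}\label{thm:exact}
Suppose $\dim M\ge4$. Every separable metric space embeds into the open subsets of $M$, equipped with $d^{(M,\lambda)}_{SM}$, with distortion arbitrarily close to $1$. Every bounded separable metric space embeds isometrically.
\end{theorem}

Quasi-flats of finite rank were obtained in \cite{CGH} when $\dim M=4$.

\subsection{The contact Banach-Mazur distance}

The boundary of a smooth star-shaped domain determines a contact form for the standard structure on $S^{2n-1}$. The contact Banach-Mazur distance $d_{CBM}$ of Rosen and Zhang \cite[Defn.~4]{RZ} between two such forms is at most $d_I$ by definition, and at least $d_{SM}$ by \cite[Lem.~8]{RZ}. Theorem~\ref{thm:main} and Remark~\ref{rem:smooth} therefore give the following.

\begin{corollary}
Let $n\ge2$ and $\eps>0$. Every separable metric space embeds quasi-isometrically into the contact forms for the standard structure on $S^{2n-1}$, equipped with $d_{CBM}$, with multiplicative constant $1+\eps$ and additive constant $\eps$.
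\end{corollary}

\section{Proofs}

\subsection{Generating functions}\label{sec:gf}

We first collect the standard results that we need. Homology is singular homology with $\ZZ/2$ coefficients.

Our sign convention is that $\pi|z|^2$ generates $z\mapsto e^{2\pi it}z$. Let $g\in\Ham$ be generated by $H$. The \emph{action} of a fixed point $z$ is $\int (H\,dt-\lambda_0)$ along its orbit, where $\lambda_0=\frac12\sum(x_i\,dy_i-y_i\,dx_i)$. Its \emph{mean index} $\Delta(z)$ is that of the linearized flow along the orbit \cite{SZ}. Both depend only on $g$ and $z$, and both are invariant under conjugation in $\Ham$. Multiplying a symplectic path by a loop of Maslov index $m$ adds $2m$ to its mean index.

The graph of $g$ compactifies to a Lagrangian sphere in $T^*S^{2n}$. This sphere has a generating function $S:E=S^{2n}\times\RR^{N}\to\RR$ that equals a nondegenerate quadratic form $Q$ on $\RR^N$ outside a compact set. We normalize $S$ so that its critical point over $\infty\in S^{2n}$ has value $0$. Throughout, we subtract the index of $Q$ from all Morse indices and homological degrees. For $c<c'$ put
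\[ G_j^{(c,c')}(g)=H_j(\{S<c'\},\{S<c\}). \]
Increasing $c$ and $c'$ induces \emph{structure maps} between these groups. We use the following facts.

\begin{enumerate}
\item[(G1)] A smooth family in $\Ham$, with supports in a fixed compact set and parametrized by an interval or a square, has a smooth family of such generating functions with a common $Q$. Up to isomorphism, the groups $G_j^{(c,c')}(g)$ and their structure maps depend only on $g$. See \cite{S87,V92,Th,Tr}. (The statement for critical $c,c'$ follows from that for regular values by a direct limit.)

\item[(G2)] The critical points of $S$ not lying over $\infty$ correspond to the fixed points of $g$, and their values are the actions \cite{V92}.

\item[(G3)] At the critical point corresponding to $z$, the nullity of $S$ is $\dim\ker(dg(z)-I)\le 2n$, and the Morse index satisfies
\[ \bigl|\,|\ind(z)|-|\Delta(z)|\,\bigr|\le 4n. \]
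This is a weak form of the identification of the Morse index with the Conley-Zehnder index, up to sign and a shift by $n$, combined with the comparison between the latter and $\Delta$. See \cite{V87,SZ,M}.

\item[(G4)] Suppose $\partial_\tau g_\tau=X_{H_\tau}\circ g_\tau$ with $H_\tau$ compactly supported, and let $S_\tau$ be a family as in (G1). Then $\partial_\tau S_\tau=H_\tau(z)$ at the critical point corresponding to a fixed point $z$ of $g_\tau$, and $\partial_\tau S_\tau=0$ at the one over $\infty$. This is the Hamilton-Jacobi equation; see \cite{V92}.
\end{enumerate}

Two consequences will be used. Both are well known, and we include the short proofs.

\begin{lemma}\label{lem:hofer}
Suppose $g_1g_0^{-1}$ is generated by a compactly supported Hamiltonian $H$ with $|H|<\gamma$. Then the groups of $g_0$ and $g_1$ are $\gamma$-interleaved. That is, there are maps $G_j^{(c,c')}(g_i)\to G_j^{(c+\gamma,c'+\gamma)}(g_{1-i})$, $i=0,1$, which commute with the structure maps and whose compositions are structure maps.
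\end{lemma}

\begin{proof}
Take a family $S_\tau$ along the isotopy. There is a compactly supported vector field $W_\tau$ on $E$ with $|\partial_\tau S_\tau+dS_\tau(W_\tau)|<\gamma$. Indeed, $W_\tau=0$ works outside a compact set and, by (G4), near the critical points. Near a regular point the expression can be made zero, and these local choices are patched by a partition of unity. The time-one map of $W_\tau$ sends $\{S_0<c\}$ into $\{S_1<c+\gamma\}$, and its inverse sends $\{S_1<c\}$ into $\{S_0<c+\gamma\}$.
\end{proof}

Call a fixed point \emph{relevant} if $|\Delta(z)|\le 12n$.

\begin{lemma}\label{lem:irrelevant}
If no relevant fixed point of $g$ has action in an open interval $I$, then $G_j^{(c,c')}(g)=0$ for all $c<c'$ in $I$ and all $|j|\le 6n$.
\end{lemma}

\begin{proof}
Points far from the origin are relevant and have action $0$, so $0\notin I$. By taking a direct limit we may assume that $c,c'$ are regular values. By (G3), the critical points with values in $[c,c']$ have $|\ind|>8n$ and nullity at most $2n$. They form a compact set. A $C^2$-small perturbation near this set therefore replaces them by nondegenerate critical points with $|\ind|>6n$, and the claim follows from Morse theory.
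\end{proof}

We also need two classical facts about $\Ham$.

\begin{enumerate}
\item[(S)] \emph{Sikorav's estimate} \cite[\S5.6]{HoZ}. There is a constant $C_S>0$ such that the time-one map of any Hamiltonian compactly supported in $B(a)$ is also generated by a compactly supported Hamiltonian $H$ on $\CC^n$ with $|H|\le C_Sa$. (The usual statement bounds the Hofer norm; this form follows by reparametrizing time and enlarging the constant.)

\item[(E)] \emph{Extension after restriction} \cite{EH,Sch}. A symplectic embedding of a star-shaped domain into $\CC^n$ agrees, on any given compact subset, with an element of $\Ham$.
\end{enumerate}

\subsection{Comparing profiles}

In this subsection and the next we assume Theorem~\ref{thm:int}, which is proved in Section~\ref{sec:int}. Fix an irrational $\alpha_0$ and the corresponding $\theta$. To $h\in C[0,1]$ associate the toric star-shaped domain
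\[ X(h)=\mu^{-1}\{r\nu(\alpha):0\le\alpha\le1,\ 0\le r<e^{h(\alpha)}\}. \]
With $\|\cdot\|$ denoting the uniform norm, we have $d_I(X(h),X(h'))=\|h-h'\|$.

\begin{lemma}\label{lem:compare}
Let $b$ and $J$ be as in Theorem~\ref{thm:int}, and let $a>0$. Suppose that $h'<\ln(ab)$ on $[0,1]$ and that $h'\le\ln(\theta a)$ outside $J$. Then, for every $h\in C[0,1]$ and $\alpha\in J$,
\[ d_{SM}(X(h),X(h'))\ge h(\alpha)-\max\{h'(\alpha),\ln a\}. \]
\end{lemma}

\begin{proof}
Put $r=\max\{e^{h'(\alpha)},a\}\in[a,ab)$ and $w=r\nu(\alpha)$. Then $X(h')$ is disjoint from $F_w$ and contained in $B(\theta a)\cup\mu^{-1}(N(J,ab))$. If the inequality fails, then $T^{-1}\cdot X(h)$ embeds into $X(h')$ for some $T$ with $\ln T<h(\alpha)-\ln r$. This domain contains $F_w$. By (E), some $\phi\in\Ham$ maps $F_w$ into $X(h')$, which contradicts Theorem~\ref{thm:int}.
\end{proof}

This already handles bounded spaces. Take $a=e^{-R}$ and $b=e^{2R+1}$. Copy a function $f\in C[0,1]$ with $\|f\|\le R$ onto a closed subinterval of $J$, and interpolate linearly, inside $J$, to the constant $\ln(\theta a)$. By Lemma~\ref{lem:compare}, this embeds the ball of radius $R$ in $C[0,1]$ isometrically into $\cS_{2n}$.

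\subsection{Proof of Theorem~\ref{thm:main}}

The interval $J$ shrinks as $R$ grows, so one interval cannot serve for all of $C[0,1]$. We use a sequence of intervals, each active for a bounded range of $\|f\|$. Gluing embeddings over annuli in this way is a familiar device in metric geometry; see for example \cite{BL}.

By the Fr\'echet and Banach-Mazur theorems, every separable metric space embeds isometrically into $C[0,1]$. We may therefore take $Z=C[0,1]$ and $Z_0=\{\|f\|\le R\}$. It suffices to prove the theorem for $\eps<1/3$, with $1-3\eps$ in place of $1-\eps$.

Put $L=-\ln\theta>0$, and set
\[ t_0=0,\qquad t_k=\frac{3R+L}{\eps^k}\quad(k\ge1),\qquad T_k=\frac{(2+\eps)t_{k+2}+L}{\eps}>t_{k+2}. \]
For $t\ge0$ define
\[ \beta(t)=-t-L,\qquad q_k(t)=\min\{(1+\eps)t-\eps t_k,\ (2+\eps)t_{k+2}-(1+\eps)t\}. \]
Each $q_k$ is $(1+\eps)$-Lipschitz, and
\begin{align}
q_k(t)&\ge t &&\text{if } t_k\le t\le t_{k+2},\label{eq:on}\\
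q_k(t)&\le\beta(t) &&\text{if } t\ge T_k\ \text{ or }\ 3t+L\le\eps t_k.\label{eq:off}
\end{align}

Let $J_k$ be an interval given by Theorem~\ref{thm:int} for $b=e^{2T_k}$. That theorem remains true when $J$ is shrunk, so we may assume $J_0\supset J_1\supset\cdots$. Inductively choose continuous functions $\omega_k:[0,1]\to[0,1]$ with pairwise disjoint supports, such that $\operatorname{supp}\omega_k\subset J_k\setminus\{\alpha_0\}$ and $\omega_k=1$ on a closed interval $I_k$ of positive length. Choose continuous maps $\pi_k:[0,1]\to[0,1]$ with $\pi_k(I_k)=[0,1]$.

For $f\in C[0,1]$ with $\|f\|=t$, define
\[ h_f=\beta(t)+\sum_{k\ge0}\omega_k\cdot\bigl(\min\{f\circ\pi_k,\,q_k(t)\}-\beta(t)\bigr)_+,\qquad X_f=X(h_f). \]
By \eqref{eq:off} the sum is finite, so $h_f$ is continuous. We have $\beta(t)\le h_f\le t$, and by \eqref{eq:on},
\begin{equation}\label{eq:copy}
h_f=f\circ\pi_k\ \text{ on } I_k\qquad\text{if } t_k\le\|f\|\le t_{k+2}.
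\end{equation}

\emph{The upper bound.} For fixed $\alpha$, the number $h_f(\alpha)$ is a fixed convex combination of $\beta(\|f\|)$ and
\[ \max\bigl\{\beta(\|f\|),\ \min\{f(\pi_k(\alpha)),q_k(\|f\|)\}\bigr\} \]
for a single $k$. Hence $\|h_f-h_g\|\le(1+\eps)\|f-g\|$. If $\|f\|\le R$, then \eqref{eq:on} and \eqref{eq:off} give
\[ h_f=(1-\omega_0)\beta(\|f\|)+\omega_0\cdot f\circ\pi_0. \]
So $\|h_f-h_g\|\le\|f-g\|$ on $Z_0$.

\emph{The lower bound.} We claim that for all $f$ and $g$,
\begin{equation}\label{eq:lower}
d_{SM}(X_f,X_g)\ge h_f(\alpha)-\max\{h_g(\alpha),-\|g\|\}
\end{equation}
whenever $\|g\|<T_k$ and $\alpha\in I_k$. Let $t=\|g\|$, and let $l\le k$ be the least index with $t<T_l$. The terms of $h_g$ with index less than $l$ vanish by \eqref{eq:off}, and the others are supported in $J_l$. With $a=e^{-t}$ and $b=e^{2T_l}$, we thus have $h_g=\ln(\theta a)$ outside $J_l$, and $h_g\le t<\ln(ab)$ everywhere. Since $I_k\subset J_l$, the claim follows from Lemma~\ref{lem:compare}.

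Now suppose $\|g\|\le\|f\|$, and let $k\ge0$ be least with $\|f\|\le t_{k+2}$. Then \eqref{eq:copy} applies to $f$. Moreover \eqref{eq:lower} holds on $I_k$, both as written and with $f$ and $g$ exchanged.

If $\|g\|\ge t_k$, then \eqref{eq:copy} also applies to $g$, and we get $d_{SM}(X_f,X_g)\ge\|f-g\|$. This covers all pairs in $Z_0$, for which $k=0$.

If $\|g\|<t_k$, then $k\ge1$ and $\|f\|>t_{k+1}$. Hence $\|g\|\le\eps\|f\|$ and $L\le\eps\|f\|$. Choose $\alpha\in I_k$ with $|h_f(\alpha)|=\|f\|$. If $h_f(\alpha)=\|f\|$, then \eqref{eq:lower} gives $d_{SM}(X_f,X_g)\ge\|f\|-\|g\|$. If $h_f(\alpha)=-\|f\|$, the exchanged inequality gives
\[ d_{SM}(X_f,X_g)\ge h_g(\alpha)+\|f\|\ge\|f\|-\|g\|-L. \]
Since $\|f-g\|\le(1+\eps)\|f\|$, in both cases
\[ d_{SM}(X_f,X_g)\ge(1-2\eps)\|f\|\ge(1-3\eps)\|f-g\|. \]
This proves Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:int}. \qed

\subsection{Proof of Theorem~\ref{thm:int}}\label{sec:int}

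By scaling we may take $a=1$. For $x\in\RR^2$, the time-one map of $\ip{x}{\mu}$ is the rotation
\[ R_x(z_1,z')=(e^{2\pi ix_1}z_1,e^{2\pi ix_2}z'). \]
For $u\in\ZZ^2$, the loop $t\mapsto R_{tu}$ has Maslov index $m(u)=u_1+(n-1)u_2$.

\begin{remark}[Idea of the proof]
Let $\psi$ be generated by a tall, narrow bump along $\phi(F_w)$. Studying the actions and indices of such a Hamiltonian goes back to Viterbo \cite{V90}. We follow the homology class created by the top of the bump through the family $R_x\psi$, suitably cut off. At lattice points $x$, a computation finds the class at action close to $\Lambda+\ip{x}{w}$, where $\Lambda$ is the height of the bump. By irrationality, every $x$ differs from a lattice point by a rotation whose Hamiltonian is small on the sector, and the small ball contributes little by (S). So the class stays near this action for all $x$. On the other hand, critical values vary with slopes close to $\mu(\phi(F_w))$. If this set misses $w$, a gradient flow in the variable $x$ kills the class.
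\end{remark}

\emph{The constants $\theta$ and $J$.} The linear forms $m$ and $\ip{\cdot}{\nu(\alpha)}$ are independent when $\alpha\ne1/n$. So, as $\alpha$ ranges over a small compact neighborhood of $\alpha_0$, only finitely many $u\in\ZZ^2$ can satisfy both $|m(u)|\le12n$ and $|\ip{u}{\nu(\alpha)}|\le1$. No nonzero $u\in\ZZ^2$ is orthogonal to $\nu(\alpha_0)$. Hence there are $\rho>0$ and an open interval $J'\subset(0,1)\setminus\{1/n\}$ containing $\alpha_0$ such that
\begin{equation}\label{eq:gap}
|\ip{u}{r\nu(\alpha)}|\ge6\rho
\end{equation}
for all $\alpha\in J'$, $r\ge1$, and $u\in\ZZ^2\setminus\{0\}$ with $|m(u)|\le12n$. Put
\[ \delta=\rho/100,\qquad\theta=\min\{1/2,\ \delta/(2C_S)\}. \]

Now let $b>1$. The numbers $\ip{u}{\nu(\alpha_0)}$, $u\in\ZZ^2$, are dense in $\RR$. Therefore the open strip $\{y:|\ip{y}{\nu(\alpha_0)}|<\delta/(2b)\}$ maps onto $\RR^2/\ZZ^2$. By compactness of the torus, so does a bounded subset $Y$ of the strip, which we take to contain $0$. Since $Y$ is bounded, a sufficiently small open interval $J\subset J'$ around $\alpha_0$ gives
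\begin{equation}\label{eq:small}
\RR^2=\ZZ^2+Y,\qquad |\ip{y}{p}|<\delta\quad\text{for all } y\in Y,\ p\in N(J,b).
\end{equation}
We show that this $J$ works. Let $w$ and $\phi$ satisfy the hypotheses of the theorem, and suppose for a contradiction that $w\notin\mu(\phi(F_w))$.

\medskip
\emph{A two-parameter family.} Choose a closed disc $U\subset\RR^2_{>0}$ centered at $w$, so small that the compact set $C=\mu(\phi(\mu^{-1}(U)))$ satisfies
\[ C\subset\mu(B(\theta))\cup N(J,b),\qquad\kappa:=\operatorname{dist}(w,C)>0. \]
Choose smooth functions $\chi_1,\chi_2:\RR^2_{\ge0}\to[0,1]$, compactly supported in the relatively open sets $\mu(B(\theta))$ and $N(J,b)$ respectively, such that $\chi=\chi_1+\chi_2$ equals $1$ near $C$. Let $\Phi_x\in\Ham$ be the time-one map of $\ip{x}{\mu}\chi(\mu)$. Functions of $\mu$ Poisson commute, so $\Phi_{x+x'}=\Phi_x\Phi_{x'}$. Near $\mu^{-1}(C)$ we have $\Phi_x=R_x$.

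Put
\[ D=[-3\rho/\kappa,\,3\rho/\kappa]^2,\qquad D'=\{x-y:x\in D,\ y\in Y\}\supset D. \]
Since $D'$ is bounded, there is $A_*>0$ exceeding the actions of all fixed points of all $\Phi_x$ with $x\in D'$. By \eqref{eq:gap}, the numbers $\ip{u}{w}$ with $u\in\ZZ^2$ and $|m(u)|\le6n$ are $6\rho$-separated. We can therefore choose $\Lambda>0$ such that
\begin{align}
|\Lambda+\ip{u}{w}|&\ge3\rho &&\text{for } u\in\ZZ^2,\ |m(u)|\le6n,\label{eq:avoid}\\
A_x:=\Lambda+\ip{x}{w}&>A_*+2\rho &&\text{for } x\in D'.\label{eq:high}
\end{align}

Fix a smooth function $k:\RR^2\to[0,1]$ supported in the closed unit disc, with a nondegenerate maximum $k(0)=1$ and no other critical point in $\{k>0\}$. For $\eta>0$ smaller than the radius of $U$, put
\[ K(p)=\Lambda\,k\bigl((p-w)/\eta\bigr). \]
Let $\psi$ be the time-one map of $K\circ\mu\circ\phi^{-1}$, and define
\[ g_x=\Phi_x\circ\psi. \]
The number $\eta$ is chosen last, in Lemma~\ref{lem:spectrum}.

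The Hamiltonian of $\psi$ is supported in the $\psi$-invariant set
\[ \mathcal U=\phi\bigl(\mu^{-1}\{|p-w|\le\eta\}\bigr)\subset\mu^{-1}(C). \]
A fixed point of $g_x$ outside $\mathcal U$ is a fixed point of $\Phi_x$ with the same action. So by \eqref{eq:high}, for $x\in D'$,
\begin{equation}\label{eq:inU}
\text{every fixed point of $g_x$ with action at least $A_x-2\rho$ lies in $\mathcal U$.}
\end{equation}

Take a smooth family $S_x:E\to\RR$ of generating functions for $g_x$, $x\in D$, and define
\[ \Sigma:D\times E\to\RR,\qquad\Sigma(x,\xi)=S_x(\xi)-A_x. \]
For $O\subset D$ and $s\in\RR$, let $P_O(s)$ be the pair
\[ \bigl(\{\Sigma<s\}\cap(O\times E),\ \{\Sigma<s-\rho\}\cap(O\times E)\bigr). \]
We write $P_x(s)$ when $O=\{x\}$, and also regard this as a pair in $E$. Put $s_i=i\rho/4$ for $i=1,2,3$. The next two propositions contradict each other, and so prove the theorem.

\begin{proposition}\label{prop:zero}
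The inclusion $P_0(s_1)\to P_D(s_1)$ induces zero on homology.
\end{proposition}

\begin{proposition}\label{prop:nonzero}
If $\eta$ is sufficiently small, the inclusion $P_0(s_1)\to P_D(s_1)$ induces a nonzero map on homology.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
Suppose that $|\Sigma(x,\xi)|\le\rho$ and that $\xi$ is a critical point of $S_x$. Its value is positive, so it corresponds to a fixed point $z$ of $g_x$. By \eqref{eq:inU}, $\mu(z)\in C$. Then (G4) gives
\[ \partial_x\Sigma(x,\xi)=\chi(\mu(z))\,\mu(z)-w=\mu(z)-w, \]
which has length at least $\kappa$.

Near such a point, take the vector field $-\partial_x\Sigma/|\partial_x\Sigma|^2$, tangent to $D$. Near the other points of $\{|\Sigma|\le\rho\}$, take $-\nabla S_x/|\nabla S_x|^2$, tangent to $E$. Outside a compact set the latter is $-\nabla Q/|\nabla Q|^2$. A partition of unity gives a bounded vector field $W$ near $\{|\Sigma|\le\rho\}$ with $d\Sigma(W)=-1$, whose $D$-component has length at most $2/\kappa$. Multiply $W$ by a function of $\Sigma$ with values in $[0,1]$, supported in $(-\rho,\rho)$ and equal to $1$ on $[s_1-\rho,s_1]$.

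A trajectory starting over $x=0$ stays over $\{|x|\le2\rho/\kappa\}$, hence over the interior of $D$, up to time $\rho$. The function $\Sigma$ does not increase along it. If it starts in $\{\Sigma<s_1\}$, then at time $\rho$ it lies in $\{\Sigma<s_1-\rho\}$. Thus the inclusion is homotopic, through maps of pairs, to a map into the second member of $P_D(s_1)$.
\end{proof}

It remains to prove Proposition~\ref{prop:nonzero}. We begin at the lattice points.

\begin{lemma}\label{lem:spectrum}
For sufficiently small $\eta$, the following holds for every $v\in D'\cap\ZZ^2$. Each relevant fixed point of $g_v$ with action within $2\rho$ of $A_v$ has action within $\delta$ of $A_v$. When $v=0$, these fixed points are exactly the points of $\phi(F_w)$.
\end{lemma}

\begin{proof}
Let $z$ be such a fixed point. By \eqref{eq:inU}, $z\in\mathcal U$. Since $\Phi_v$ is the identity near $\mathcal U$, the point $z$ is fixed by $\psi$. Put $\zeta=\phi^{-1}(z)$ and $p=\mu(\zeta)=w+\eta q$, so that $|q|\le1$. The flow of $K\circ\mu$ acts on $F_p$ by $R_{t\nabla K(p)}$, and $\RR^2/\ZZ^2$ acts freely on $F_p$. Hence
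\[ u:=\nabla K(p)=(\Lambda/\eta)\nabla k(q)\in\ZZ^2. \]
The linearized flow of $K\circ\mu$ at $\zeta$ is
\begin{equation}\label{eq:lin}
R_{tu}\circ\Bigl(I+t\sum_{i,j}\partial_i\partial_jK(p)\,X_{\mu_i}\otimes d\mu_j\Bigr).
\end{equation}
The second factor is unipotent because $d\mu_j(X_{\mu_i})=0$, so this path has mean index $2m(u)$. The action of $\zeta$ is $K(p)-\ip{u}{p}$. Near $\mathcal U$, the isotopy $\Phi_{tv}$ is the loop $R_{tv}$, which adds $0$ to the action and $2m(v)$ to the mean index. As a fixed point of $g_v$, the point $z$ therefore has
\[ \text{action } K(p)-\ip{u}{p},\qquad\Delta(z)=2m(u+v). \]
In particular $|m(u+v)|\le6n$.

There are finitely many $v$. So it suffices to fix $v$, take any sequence of such fixed points with $\eta\to0$, and verify the conclusion along a subsequence. Both $m(u)$ and $\ip{u}{p}$ stay bounded, and $p\to w$. Since $m$ and $\ip{\cdot}{w}$ are independent, $u$ stays bounded. Pass to a subsequence on which $u$ is constant and $q\to q_\infty$. Then $\nabla k(q_\infty)=0$, so $k(q_\infty)\in\{0,1\}$. The action minus $A_v$ converges to
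\[ \Lambda\bigl(k(q_\infty)-1\bigr)-\ip{u+v}{w}\in[-2\rho,2\rho]. \]
By \eqref{eq:avoid}, $k(q_\infty)\ne0$. So $k(q_\infty)=1$, and then \eqref{eq:gap} forces $u=-v$. Thus the action converges to $A_v$.

If $v=0$, then $u=0$. Eventually $q$ is then a critical point of $k$ with $k(q)>0$, so $q=0$ and $z\in\phi(F_w)$. Conversely, each point of $\phi(F_w)$ is fixed by $g_0=\psi$, with action $\Lambda=A_0$ and mean index $0$.
\end{proof}

Fix $\eta$ as in the lemma. The Hessian of $K$ at $w$ is nondegenerate. So \eqref{eq:lin} shows that $\ker(d\psi-I)$ is exactly the tangent space of $\phi(F_w)$ at each of its points. By (G3), $\phi(F_w)$ corresponds to a connected Morse-Bott critical manifold of $S_0$. Its index $j_0$ satisfies $|j_0|\le4n$.

For $x\in D'$ consider the persistence module
\[ M_x^j(s)=G_j^{(A_x+s-\rho,\,A_x+s)}(g_x),\qquad s\in\RR. \]
For $x\in D$ this is $H_j(P_x(s))$. Say that a persistence module $M$ is \emph{$\sigma$-stable of rank $\ell<\infty$} if the structure map $M(s)\to M(s')$ has rank $\ell$ whenever
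\[ \sigma\le s,\qquad s+\sigma\le s'\le\rho-\sigma. \]
If $M'$ is $\gamma$-interleaved with such an $M$, then $M'$ is $(\sigma+2\gamma)$-stable of the same rank. Indeed, $M'(s)\to M'(s')$ factors through $M(s+\gamma)\to M(s'-\gamma)$, while $M(s-\gamma)\to M(s'+\gamma)$ factors through $M'(s)\to M'(s')$.

\begin{lemma}\label{lem:stable}
For every $x\in D$ and $j\in\{j_0-1,j_0\}$, the module $M_x^j$ is $8\delta$-stable. Moreover, on $[2\delta,\rho-2\delta]$ we have $M_0^{j_0}(s)\cong\ZZ/2$, and the structure maps of $M_0^{j_0}$ are isomorphisms.
\end{lemma}

\begin{proof}
Let $v\in D'\cap\ZZ^2$. By Lemma~\ref{lem:spectrum}, Lemma~\ref{lem:irrelevant} applies to $g_v$ on the intervals $(A_v-2\rho,A_v-\delta)$ and $(A_v+\delta,A_v+2\rho)$. Since $|j|<6n$, the exact sequences of triples show that the structure maps of $M_v^j$ are isomorphisms on $[2\delta,\rho-2\delta]$. Choosing $s$ so that both endpoints of the action window are regular values shows that these groups are finite-dimensional. Hence $M_v^j$ is $2\delta$-stable.

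For $v=0$, choose such an $s$. Perturb $S_0$ away from the Morse-Bott manifold so that all other critical points in the window are nondegenerate, with values different from $\Lambda$. As in Lemma~\ref{lem:irrelevant}, they have $|\ind|>6n$, so they do not affect homology in degree $j_0$. The Thom isomorphism gives
\[ M_0^{j_0}(s)\cong H_0(F_w)=\ZZ/2. \]

Now let $x\in D$. By \eqref{eq:small}, $x=v+y$ with $v\in D'\cap\ZZ^2$ and $y\in Y$. Then $g_x=\Phi_y g_v$, and $\Phi_y$ is the composition of the time-one maps of
\[ \ip{y}{\mu}\chi_1(\mu)\qquad\text{and}\qquad\ip{y}{\mu}\chi_2(\mu). \]
The first Hamiltonian is compactly supported in $B(\theta)$. By (S), its time-one map is generated by a Hamiltonian of absolute value less than $\delta$. The second has absolute value less than $\delta$ by \eqref{eq:small}. Finally, $|A_x-A_v|=|\ip{y}{w}|<\delta$ because $w\in N(J,b)$. By Lemma~\ref{lem:hofer}, the modules $M_x^j$ and $M_v^j$ are $3\delta$-interleaved. So $M_x^j$ is $8\delta$-stable.
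\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonzero}]
The functions $S_x$ all agree outside a compact set. We can therefore triangulate $D$, with $0$ as a vertex, so finely that $|\Sigma(x,\cdot)-\Sigma(x',\cdot)|<\delta$ whenever $x$ and $x'$ lie in a common open star. Let $O_\tau$ be the open star of a simplex $\tau$. It is contractible, and it is the intersection of the open stars of the vertices of $\tau$. Write $P_\tau(s)=P_{O_\tau}(s)$, and denote the vertex at $0$ by $\tau_0$.

Fix $j\in\{j_0-1,j_0\}$ and $i\in\{1,2\}$, and put
\[ \mathcal I_i^j(\tau)=\operatorname{im}\bigl(H_j(P_\tau(s_i))\to H_j(P_\tau(s_{i+1}))\bigr). \]
We claim that these spaces form a local system on $D$. In other words, if $\tau$ is a face of $\tau'$, then the inclusion $O_{\tau'}\subset O_\tau$ induces an isomorphism $\mathcal I_i^j(\tau')\to\mathcal I_i^j(\tau)$.

Choose $x\in O_{\tau'}$, and let $\ell$ be the rank with which $M_x^j$ is $8\delta$-stable. There are inclusions of pairs
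\[ P_\tau(s_i)\subset O_\tau\times P_x(s_i+\delta)\subset O_\tau\times P_x(s_{i+1}-\delta)\subset P_\tau(s_{i+1}). \]
Since $\delta=\rho/100$, the middle inclusion has rank $\ell$ on $H_j$. So $\dim\mathcal I_i^j(\tau)\le\ell$, and likewise $\dim\mathcal I_i^j(\tau')\le\ell$. On the other hand, consider the composition
\[ P_x(s_i)\to P_{\tau'}(s_i)\to P_{\tau'}(s_{i+1})\to P_\tau(s_{i+1})\to P_x(s_{i+1}+\delta), \]
where the last map is the projection to $E$. It induces a structure map of $M_x^j$ of rank $\ell$. So $\mathcal I_i^j(\tau')\to\mathcal I_i^j(\tau)$ has rank at least $\ell$, which proves the claim. As $D$ is contractible,
\begin{equation}\label{eq:local}
H_2(D;\mathcal I_i^j)=0,\qquad\mathcal I_i^j(\tau_0)\xrightarrow{\ \cong\ }H_0(D;\mathcal I_i^j).
\end{equation}

The open stars of the vertices cover $D$. They give a Mayer-Vietoris spectral sequence, natural in $s$,
\[ \mathcal E^1_{p,q}(s)=\bigoplus_{\dim\tau=p}H_q(P_\tau(s))\ \Longrightarrow\ H_{p+q}(P_D(s)). \]
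It is concentrated in the columns $p=0,1,2$. Hence the kernel of the edge map $\mathcal E^2_{0,j_0}(s)\to H_{j_0}(P_D(s))$ is the image of
\[ d^2:\mathcal E^2_{2,j_0-1}(s)\to\mathcal E^2_{0,j_0}(s). \]

Let $e$ generate $H_{j_0}(P_0(s_1))\cong\ZZ/2$. Through $P_0(s_1)\subset P_{\tau_0}(s_1)$ it defines a class $\bar e\in\mathcal E^2_{0,j_0}(s_1)$. Suppose that $e$ vanishes in $H_{j_0}(P_D(s_1))$. Then $\bar e$ lies in the image of $d^2$. The map
\[ \mathcal E^2_{2,j_0-1}(s_1)\to\mathcal E^2_{2,j_0-1}(s_2) \]
factors through $H_2(D;\mathcal I_1^{j_0-1})=0$. By naturality, $\bar e$ maps to zero in $\mathcal E^2_{0,j_0}(s_2)$, and hence also in $H_0(D;\mathcal I_2^{j_0})$. By \eqref{eq:local}, $e$ then vanishes in $H_{j_0}(P_{\tau_0}(s_3))$. Projecting to $E$, we find that $e$ vanishes in $M_0^{j_0}(s_3+\delta)$. This contradicts Lemma~\ref{lem:stable}.
\end{proof}

This completes the proof of Theorem~\ref{thm:int}, and with it that of Theorem~\ref{thm:main}.

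\subsection{Proof of Theorem~\ref{thm:exact}}

We transplant domains into $M$ by the construction of \cite[\S2.5]{CGH}. Let $\dim M=2n$ and fix a Darboux ball $\iota:B(a_0)\to M$. For $T\ge1$, the formula
\[ \iota_T(z)=\mathcal L^{\ln T}\bigl(\iota(z/\sqrt T)\bigr) \]
defines a symplectic embedding of $B(Ta_0)$. For each $X\in\cS_{2n}$ choose $T\ge1$ with $\overline X\subset B(Ta_0)$, and put $\widehat X=\iota_T(X)$. Two choices of $T$ are joined by a path of symplectic embeddings of a closed ball containing $X$. The resulting sets therefore differ by a compactly supported Hamiltonian diffeomorphism of $M$.

For $T'\ge1$ we have $T'\cdot\iota_T(X)=\iota_{T'T}(T'\cdot X)$. So an inclusion $X'\subset T'\cdot X$ gives a Hamiltonian diffeomorphism taking $\widehat{X'}$ into $T'\cdot\widehat X$. Conversely, any such diffeomorphism gives a symplectic embedding $X'\hookrightarrow T'\cdot X$. Hence
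\[ d_{SM}(X,X')\le d^{(M,\lambda)}_{SM}(\widehat X,\widehat{X'})\le d_I(X,X'), \]
and the result follows from Theorem~\ref{thm:main}. \qed

\end{document}
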